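# You can't choose a point: universal hypersurfaces, plane curves, and the Birman sequence in genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Farb's conjecture that one cannot continuously choose a point on every smooth hypersurface of degree $d\ge3$ in $\mathbb{CP}^N$, $N\ge2$. For plane curves of degree $d\ge4$ we show that no such choice exists even over a finite cover of the parameter space. Hence no finite number of distinct points can be chosen continuously. As a corollary, the Birman exact sequence does not virtually split in genus 3, the one genus $g\ge 2$ not covered by Chen and Salter.

## 1. Introduction

Let $U_{d,N}$ be the space of smooth degree $d$ hypersurfaces in $\mathbb{CP}^N$. An *$m$-multisection* ($m\ge1$) is a continuous choice of an unordered set of $m$ distinct points on each $X\in U_{d,N}$. A *section* is a 1-multisection.

A *virtual section* is a connected finite unbranched cover $\pi:Y\to U_{d,N}$ together with a continuous choice of a point $s(y)$ on the hypersurface $\pi(y)$. Different sheets may choose the same point. Every multisection gives a virtual section.

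Farb asked for which $(d,N,m)$ a multisection exists [Fa, Question 3.1]. He noted that even the case $m=1$ was open, and made the following conjecture.

**Conjecture** ("You can't choose a point", [Fa, Conjecture 3.2]). For $d\ge3$ and $N\ge2$ there is no continuous section over $U_{d,N}$.

### Previous results

To my knowledge, the only case of the conjecture in the literature is that of plane cubics. There W. Chen proved that $9\mid m$ [Ch]. Banerjee and Chen excluded $m=18$ and constructed non-algebraic multisections [BC]. Yao excluded all $m\equiv18\pmod{36}$ [Ya].

For abstract curves, the corresponding question is whether the Birman sequence
$$1\to\pi_1(\Sigma_g)\to \mathrm{Mod}(\Sigma_g,*)\to \mathrm{Mod}(\Sigma_g)\to1$$
splits over a finite-index subgroup. It does for $g=2$. L. Chen and Salter, repairing an argument of Mess, proved that it does not for $g\ge4$ [CS]. Their proof cuts the surface into two pieces of genus at least 2, so it does not apply to $g=3$. Their theorem also does not settle the question for plane curves, because a section need not factor through the monodromy group. For algebraic and arithmetic sections of universal curves, see [Ha, LW].

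### New results

**Theorem A.** *Farb's conjecture holds. More precisely, let $d\ge3$ and $N\ge2$, and suppose there is an $m$-multisection over $U_{d,N}$. Then $m\ge N+1$. Moreover,*
$$m\equiv0\ \text{ or }\ N+1\pmod p$$
*for every prime $p$ modulo which $1-d$ has multiplicative order $N+1$.*

**Theorem B.** *For $d\ge4$ there is no virtual section over $U_{d,2}$. In particular, there is no $m$-multisection for any $m$.*

This answers the continuous, holomorphic and algebraic forms of Farb's question for all plane curves of degree at least 4.

**Corollary C.** *The Birman sequence does not split over any finite-index subgroup of $\mathrm{Mod}(\Sigma_3)$. Together with* [CS], *for $g\ge2$ it virtually splits if and only if $g=2$.*

Theorem B does not extend to all higher-dimensional hypersurfaces: intersecting pairs of lines give a virtual section for cubic surfaces. We do not decide whether multisections of large degree exist when $N\ge3$.

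### Method and credit

The starting point is Yao's idea [Ya] of restricting a multisection to a loop of finite order. The sheets fixed by the loop are homotopically pinned to special points of the curve, and no two can be pinned to the same point. The other sheets lie in free orbits, which gives a congruence.

Theorem A carries this out in every dimension, using an automorphism of the Klein hypersurface. We use the equivariant orbit map of [Ch]. Yao's braid argument is replaced by Chern classes and a Borsuk–Ulam argument in the style of [FH].

Yao pins a sheet by evaluating its cocycle on two commuting elements, one of which is $-I$. For Theorem B we apply the same identity to powers of commuting Dehn twists, which survive in every finite cover. A relation in the braid group $B_4$ then forces a numerical invariant of the sheets to vanish. Near a union of $d$ lines it cannot vanish. Lifts of commuting twists are also studied in [CS], and dual graphs of degenerations are used to obstruct sections in [LLSS].

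## 2. Proof of Theorem A

Put $n=N+1$ and $q=1-d$. Let $p$ be a prime modulo which $q$ has order $n$, and let $\zeta=e^{2\pi i/p}$. Index coordinates by $\mathbb Z/n$, and let $X$ be the Klein hypersurface
$$F=\sum_j x_j^{d-1}x_{j+1}=0 .$$

This hypersurface is smooth. At a singular point, $(d-1)x_j^{d-2}x_{j+1}+x_{j-1}^{d-1}=0$ for all $j$. So if one coordinate vanishes, all do. Otherwise the nonzero monomials $\mu_j=x_j^{d-1}x_{j+1}$ satisfy $\mu_{j-1}=q\mu_j$. This forces $q^n=1$ in $\mathbb Z$, which is false.

Let $K=\mathrm{SU}(n)$ and $D=\mathrm{diag}(\zeta^{q^j})$. The residues $q^j$ are the $n$ distinct $n$-th roots of unity in $\mathbb F_p$. Their sum is zero, so $D\in K$. The matrix $D$ has order $p$ and preserves $F$.

Let $R\in K$ be a scalar multiple of the cyclic shift $e_j\mapsto e_{j+1}$. Then $RX=X$ and $DR=RD^q$.

Let $Q=\langle D\rangle\backslash K$. Let $t\in H^2(B\langle D\rangle;\mathbb F_p)$ be the first Chern class of the character $D\mapsto\zeta$, and use the same letter for its pullback to $Q$.

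**Lemma 2.1.** *We have $t^{n-1}\ne0$ in $H^{2n-2}(Q;\mathbb F_p)$.*

*Proof.* Use the Serre spectral sequence of the homotopy fibration $K\to Q\to B\langle D\rangle$. The ring $H^*(K;\mathbb F_p)$ is exterior on classes of degree $2j-1$, for $2\le j\le n$. These transgress to the Chern classes $c_j$ of the representation $\mathbb C^n$ of $\langle D\rangle$. The total Chern class is
$$\prod_j(1+q^jt)=1-(-t)^n .$$
So $c_j=0$ for $0<j<n$, and by multiplicativity all differentials $d_r$ with $r<2n$ vanish. No later differential can hit $t^{n-1}$. ∎

Let $M$ be an $m$-multisection. The sets $g\cdot M(g^{-1}X)\subset X$, for $g\in K$, form an $m$-sheeted cover of the simply connected space $K$. They are therefore the values of $m$ continuous maps $f:K\to X$ that are pairwise distinct at every point. Call these maps *sheets*. The stabilizer of $X$ in $K$ permutes the sheets by
$$(\gamma f)(g)=\gamma f(\gamma^{-1}g).$$

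Let $f$ be a sheet fixed by $D$, so that $f(Dg)=Df(g)$. Say that $f$ has *type* $\lambda$ if it has a continuous lift $\tilde f:K\to S^{2n-1}\subset\mathbb C^n$ with
$$D\tilde f(g)=\lambda\,\tilde f(Dg)\qquad\text{for all }g. \tag{1}$$
Necessarily $\lambda^p=1$.

**Lemma 2.2.** *Every $D$-fixed sheet has exactly one type. If $f$ has type $\lambda$, then $Rf$ is $D$-fixed and has type $\lambda^q$.*

*Proof.* Since $H^2(K;\mathbb Z)=0$, some lift $\tilde f$ exists. Since $K$ is simply connected, $D\tilde f(g)=e^{i\theta(g)}\tilde f(Dg)$ for a continuous real function $\theta$.

The sum $\sum_{j=0}^{p-1}\theta(D^jg)$ lies in $2\pi\mathbb Z$, so it is a constant $p\theta_0$. The function
$$u(g)=\frac1p\sum_{j=0}^{p-1}j\,\bigl(\theta(D^jg)-\theta_0\bigr)$$
satisfies $u(Dg)-u(g)=\theta(g)-\theta_0$. Hence $e^{iu}\tilde f$ satisfies (1) with $\lambda=e^{i\theta_0}$.

Any two lifts differ by a factor $e^{iv}$ with $v$ continuous and real. If both satisfy an equation of the form (1), then $v(Dg)-v(g)$ is constant. Summing over an orbit of $D$ shows that the constant is zero. So the type is unique.

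Finally, $DR\tilde f(R^{-1}g)=RD^q\tilde f(R^{-1}g)=\lambda^qR\tilde f(R^{-1}Dg)$. ∎

**Lemma 2.3.** *The type of a $D$-fixed sheet is an eigenvalue of $D$. Distinct $D$-fixed sheets have distinct types.*

*Proof.* Let $V_\lambda$ be $\mathbb C^n$ with the generator $D$ acting as $\lambda^{-1}D$. Equation (1) says that $\tilde f:K\to V_\lambda$ is equivariant. Its image lies in $W=\{F=0\}\cap S^{2n-1}$, an invariant manifold of dimension $2n-3$.

If $\lambda$ is not an eigenvalue of $D$, the action on $W$ is free. Then $Q\to B\langle D\rangle$ factors up to homotopy through the $(2n-3)$-manifold $\langle D\rangle\backslash W$. This gives $t^{n-1}=0$, contradicting Lemma 2.1.

Now suppose two distinct sheets have type $\lambda=\zeta^{q^h}$. Their lifts are linearly independent at every point. They give two everywhere independent sections of the rank $n$ bundle on $Q$ associated with $V_\lambda$. So its class $c_{n-1}$ vanishes. But modulo $p$,
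$$c_{n-1}=\prod_{j\ne h}(q^j-q^h)\;t^{n-1},$$
which is nonzero by Lemma 2.1. ∎

The map $\lambda\mapsto\lambda^q$ permutes the $n$ eigenvalues of $D$ transitively. By Lemmas 2.2 and 2.3, the number of $D$-fixed sheets is $0$ or $n$. All other sheets lie in orbits of size $p$. Hence $m\equiv0$ or $n\pmod p$. Since $n\mid p-1$, it follows that $m\ge n$.

It remains to find such a prime. Zsigmondy's theorem [Zs] states that if $a\ge2$, $e\ge3$ and $(a,e)\ne(2,6)$, then $a$ has order exactly $e$ modulo some prime. Take $a=d-1$ and
$$e=\begin{cases}2n&n\text{ odd},\\ n/2&n\equiv2\pmod 4,\\ n&n\equiv0\pmod4.\end{cases}$$
In each case $e\ge3$, and if $a$ has order $e$ then $q=-a$ has order $n$. The only exception is $d=n=3$, where $9\mid m$ by [Ch, Theorem 2]. This proves Theorem A. ∎

## 3. Affine functions attached to a virtual section

From now on $N=2$ and $d\ge4$. Let $P$ be the projective space of all degree $d$ plane curves, $\Delta$ the discriminant, and $U=P\setminus\Delta$. For $B\subset P$ write $B^*=B\setminus\Delta$.

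For a base point $b\in U$, with curve $C_b$, put $\Pi=\pi_1(U,b)$ and $H=H_1(C_b;\mathbb Q)$. We compose loops so that monodromy is a left action.

### 3.1. Standard facts

We use the following classical results [Di, GLS, La].

**(F1)** Suppose the singular scheme of a reduced curve $z$, defined locally by $(f,f_x,f_y)$, imposes independent conditions on forms of degree $d$. Then near $z$ the space $P$ is the product of a smooth factor and the bases of the miniversal deformations of the singular points, and $\Delta$ is the union of the pulled-back discriminants.

The hypothesis holds whenever the scheme has length at most $d+1$. It also holds for $d$ lines in general position, since products of $d-2$ of the lines separate the nodes.

**(F2)** A *meridian* is an element of $\Pi$ represented by a small positive loop around the locus of one-nodal curves, joined to $b$ by a path. All meridians are conjugate. A meridian acts by the Dehn twist about its vanishing cycle. With a suitable sign convention for the intersection form, it acts on $H$ by
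$$x\mapsto x+\langle x,a\rangle a,$$
where the vanishing class $a$ is defined up to sign. An *oriented meridian* is a pair $(\tau,a)$.

**(F3)** (Zariski) For a general line $\Lambda'\subset P$, the map $\pi_1(\Lambda'\cap U)\to\pi_1(U)$ is onto.

**(F4)** (Lefschetz) The vanishing cycles of a Lefschetz pencil of hyperplane sections of a simply connected smooth projective surface span the first homology of a smooth member.

**The union of $d$ lines.** Fix a line $\ell\subset\mathbb{CP}^2$. Choose lines $L_1,\dots,L_d$ such that $\ell,L_1,\dots,L_d$ are in general position. Let $B_0$ be a small polydisc about $L_1\cup\dots\cup L_d$ as in (F1). Then $\pi_1(B_0^*)=\mathbb Z^E$, where $E$ is the edge set of the complete graph on $\{1,\dots,d\}$. It is generated by meridians $\tau_{ij}=\tau_{ji}$.

Their vanishing cycles $c_{ij}$ are disjoint. They cut a nearby smooth curve $\Sigma$ into pieces $\Sigma_1,\dots,\Sigma_d$, each a sphere with $d-1$ holes. Orient $c_{ij}$ as part of $\partial\Sigma_i$, and let $a_{ij}$ be its class. Then
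$$a_{ji}=-a_{ij},\qquad \sum_{j\ne i}a_{ij}=0. \tag{2}$$
When orientations do not matter we write $\tau_e,c_e,a_e$ for $e\in E$.

Because $d\ge4$, for distinct edges $e,e'$ there is a triangle containing $e$ but not $e'$. It gives a loop in $\Sigma$ that crosses $c_e$ once and misses $c_{e'}$. Therefore
$$\text{the classes }a_e\ (e\in E)\text{ are pairwise linearly independent.} \tag{3}$$

**Lemma 3.1.** *Let $(\tau,a)$ be an oriented meridian. Let $W$ be the span of the classes $a'\notin\mathbb Qa$ of the meridians commuting with $\tau$. Then $W\supset a^\perp$.*

*Proof.* Since all meridians are conjugate, (2) and (3) show that $a\ne0$ and $a\in W$. It remains to show, for one convenient $\tau$, that $W\cap a^\perp$ maps onto $a^\perp/\mathbb Qa$.

The curves singular at a fixed point $o$ form a very ample linear system on the blow-up of $\mathbb{CP}^2$ at $o$. Its singular members form an irreducible variety. The members given by plane curves with exactly two nodes form a nonempty open subset of that variety, by (F1). So a general pencil in this system is a Lefschetz pencil whose singular members are two-nodal plane curves. All but finitely many of its members are one-nodal plane curves.

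Fix a one-nodal member $C_0$, and let $\tau$ be a small normal circle to $\Delta$ at $C_0$. Then $a^\perp/\mathbb Qa$ is the first homology of the normalization of $C_0$.

Choose vanishing paths in the pencil that pass only through one-nodal curves until their endpoints. Drag the normal circle, with its base point, along such a path. At the endpoint $\Delta$ has two branches crossing normally, and the dragged circle is the meridian of one of them. The meridian of the other, carried back along the path of the base point, is a meridian commuting with $\tau$.

Its class lies in $a^\perp$ and projects to the corresponding vanishing class of the pencil. These classes span $a^\perp/\mathbb Qa$ by (F4). ∎

### 3.2. The functions $\varphi_{\tau,a}$

Suppose, for a contradiction, that $(\pi:Y\to U,\ s)$ is a virtual section. For $y\in Y$ write $C_y=C_{\pi(y)}$. Let $D_y$ be the degree $d$ divisor cut on $C_y$ by $\ell$. Define
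$$A_y=\Bigl\{\text{rational singular 1-chains }v\text{ on }C_y:\ \partial v=s(y)-\tfrac1dD_y\Bigr\}\Big/\text{boundaries}.$$
This is an affine space over $H_1(C_y;\mathbb Q)$.

The spaces $A_y$ form a local system. To see this, trivialize the family near $y$ and take small disjoint discs around the distinct points of $\{s(y)\}\cup D_y$. At a nearby parameter, the change in the prescribed boundary has degree zero in each disc. It therefore bounds a chain in the discs, unique modulo boundaries, and adding this chain identifies the two affine spaces.

Let $S=\pi^{-1}(b)$ and $\mathcal A=\bigsqcup_{y\in S}A_y$. The group $\Pi$ acts on $\mathcal A$ by affine maps. This action covers the action on $S$, and its linear part is the usual action on $H$. For a function $f$ on $\mathcal A$, write $gf=f\circ g^{-1}$.

Put $k=|S|!$, so that $g^k$ preserves each $A_y$ for every $g\in\Pi$.

**Lemma 3.2.** *For each oriented meridian $(\tau,a)$ there is a unique function $\varphi_{\tau,a}:\mathcal A\to\mathbb Q$ with*
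$$\tau^kv=v+k\,\varphi_{\tau,a}(v)\,a .$$
*For $x\in H$ and $g\in\Pi$, it satisfies*
$$\varphi_{\tau,a}(v+x)=\varphi_{\tau,a}(v)+\langle x,a\rangle,\qquad \varphi_{\tau,-a}=-\varphi_{\tau,a},\qquad g\varphi_{\tau,a}=\varphi_{g\tau g^{-1},\,ga}. \tag{4}$$

*Proof.* Let $u=\tau^kv-v\in H$. Let $(\tau',a')$ be an oriented meridian commuting with $\tau$, with $a'\notin\mathbb Qa$, and put $u'=\tau'^kv-v$. The identity $\tau'^k\tau^kv=\tau^k\tau'^kv$ reads
$$v+u'+u+k\langle u,a'\rangle a'=v+u+u'+k\langle u',a\rangle a .$$
Hence $\langle u,a'\rangle=0$. By Lemma 3.1, $u\in(a^\perp)^\perp=\mathbb Qa$. This gives existence. Uniqueness holds since $a\ne0$, and (4) follows from the definition. ∎

## 4. An invariant along the curves containing a line

Let $Z\subset P$ be the set of curves $L\cup C$, where $L$ is a line and $C$ is a smooth curve of degree $d-1$ transverse to $L$. The set $Z$ is connected.

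By (F1), each $z\in Z$ has a polydisc neighbourhood $B$ in which $\Delta$ consists of $d-1$ coordinate hyperplanes, one for each node $\nu$. The set $Z\cap B$ lies in their intersection.

For $b\in B^*$, let $\tau_\nu$ be the corresponding meridians. They are canonical because $\pi_1(B^*)$ is abelian. Orient their vanishing cycles as the boundary of the part of $C_b$ near $L$, so that $\sum_\nu a_\nu=0$. By (4), the function
$$r=\sum_\nu\varphi_{\tau_\nu,a_\nu} \tag{5}$$
is constant on each $A_y$. It is therefore a function on $\pi^{-1}(b)$. The construction commutes with transport inside $B^*$, so $r$ is a locally constant function on $\pi^{-1}(B^*)$. It is also compatible with passing to a smaller polydisc about any point of $Z\cap B$.

Let $\mathcal F$ be the sheaf on $P$ whose sections over an open set $O$ are the locally constant functions $\pi^{-1}(O^*)\to\mathbb Q$. By the normal crossing description, $\mathcal F|_Z$ is locally constant. We have just defined a section $r$ of $\mathcal F|_Z$.

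**Proposition 4.1.** *There is $\rho\in\mathbb Q$ such that every germ of $r$ is the constant function $\rho$.*

*Proof.* Fix a line $L$ and a general pencil $C_t$ of curves of degree $d-1$. Let $\Lambda=\{L\cup C_t\}$, a projective line in $P$. All but finitely many of its points lie in $Z$. The others are of two kinds:

1. $C_t$ is transverse to $L$ and has one node, which is not on $L$.
2. $C_t$ is smooth, simply tangent to $L$ at one point, and transverse to $L$ elsewhere.

In both cases the singular scheme has length $d$, so (F1) applies.

We first show that $r|_{\Lambda\cap Z}$ extends to a section of $\mathcal F|_\Lambda$. Let $z$ be an exceptional point and $B$ a neighbourhood given by (F1). Let $\delta\subset\Lambda\cap B$ be a small disc about $z$. Choose $z'\in\delta\setminus\{z\}$ and $b\in B^*$ very close to $z'$.

It suffices to show that $r:S\to\mathbb Q$ is invariant under $\pi_1(B^*,b)$. For then it extends to an element of $\mathcal F(B)$ that agrees with $r$ at $z'$. By local constancy, the two agree along the connected set $\delta\setminus\{z\}$.

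**Case 1.** The local group is abelian and is generated by meridians with disjoint vanishing cycles. It fixes each pair $(\tau_\nu,a_\nu)$, so it fixes $r$ by (4).

**Case 2.** The curve $z$ has one tacnode and $d-3$ nodes. The miniversal deformation of the tacnode is $y^2=x^4+t_2x^2+t_1x+t_0$. So the local group is $B_4\times\mathbb Z^{d-3}$, where $B_4$ is the braid group.

At $z'$ the quartic polynomial has two double roots. We can choose standard generators $\sigma_1,\sigma_2,\sigma_3$ of $B_4$ such that $\sigma_1,\sigma_3$ are the meridians of the two corresponding nodes.

Let $\alpha_i$ be the vanishing class of $\sigma_i$, with $\alpha_1,\alpha_3$ oriented as in (5). The vanishing cycle of $\sigma_2$ meets those of $\sigma_1,\sigma_3$ once each and misses those of the other nodes. Since $\sum a_\nu=0$, we can orient it so that
$$\langle\alpha_1,\alpha_2\rangle=1,\qquad\langle\alpha_3,\alpha_2\rangle=-1,\qquad\langle\alpha_1,\alpha_3\rangle=0 .$$

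Put $\varphi_i=\varphi_{\sigma_i,\alpha_i}$. Then $r=\varphi_1+\varphi_3+\psi$, where $\psi$ is the contribution of the other nodes. By (4), the whole local group fixes $\psi$, and $\sigma_1$, $\sigma_3$ and $\mathbb Z^{d-3}$ fix $r$. It remains to prove $\sigma_2r=r$.

Let $\beta=\sigma_2\sigma_3\sigma_1^{-1}\sigma_2^{-1}$. The braid relations give
$$\beta\sigma_1\beta^{-1}=\sigma_2\sigma_3\sigma_2\sigma_3^{-1}\sigma_2^{-1}=\sigma_3 .$$
Applying the four factors of $\beta$ in turn gives
$$\alpha_1\mapsto\alpha_1-\alpha_2\mapsto-\alpha_2\mapsto-\alpha_2-\alpha_3\mapsto-\alpha_3 .$$
By (4), $\beta\varphi_1=-\varphi_3$. Hence $r-\psi=\varphi_1-\beta\varphi_1$, and telescoping gives
$$\sum_{j=0}^{k-1}\beta^j(r-\psi)=\varphi_1-\varphi_1\circ\beta^{-k}. \tag{6}$$

Now $\beta^{-k}=(\sigma_2\sigma_1\sigma_2^{-1})^k(\sigma_2\sigma_3\sigma_2^{-1})^{-k}$. These two meridians have the mutually orthogonal classes $\sigma_2\alpha_1=\alpha_1+\alpha_2$ and $\sigma_2\alpha_3=\alpha_3-\alpha_2$. By Lemma 3.2,
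$$\beta^{-k}v=v+k\,(\sigma_2\varphi_1)(v)\,(\alpha_1+\alpha_2)-k\,(\sigma_2\varphi_3)(v)\,(\alpha_3-\alpha_2).$$
Since $\langle\alpha_2,\alpha_1\rangle=-1$, the right side of (6) equals $k\,\sigma_2(\varphi_1+\varphi_3)=k\,\sigma_2(r-\psi)$. As $\psi$ is invariant, we obtain
$$\frac1k\sum_{j=0}^{k-1}\beta^jr=\sigma_2r .$$

The vectors $\beta^jr$ and $\sigma_2r$ in $\mathbb R^S$ are coordinate permutations of $r$, so they all have the same Euclidean norm. By strict convexity of the Euclidean ball, all the $\beta^jr$ are equal. Thus $\sigma_2r=r$, which finishes Case 2.

**Conclusion.** We now have a section of $\mathcal F$ over the compact set $\Lambda$. A section of a sheaf over a closed subset of a metrizable space extends to an open neighbourhood [Go, II.3.3.1]. Let $\hat r\in\mathcal F(O)$ be such an extension.

Choose $z\in\Lambda\cap Z$ and a small polydisc $B\subset O$ about $z$ on which $\hat r=r$. A general line $\Lambda'$ close to $\Lambda$ lies in $O$ and contains a point $b\in B^*$. By (F3), $\pi^{-1}(\Lambda'\cap U)$ is connected. So $\hat r$ takes a single value $\rho$ on $\pi^{-1}(b)$.

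Every component of $\pi^{-1}(B^*)$ meets this fibre, so the germ of $r$ at $z$ is the constant $\rho$. Since $Z$ is connected and $\mathcal F|_Z$ is locally constant, the same holds at every point of $Z$. ∎

Return to the neighbourhood $B_0$ of the union of $d$ lines. Take $b\in B_0^*$ and put $\varphi_{ij}=\varphi_{\tau_{ij},a_{ij}}$.

**Corollary 4.2.** *For each $i$, we have $\sum_{j\ne i}\varphi_{ij}=0$ on $\mathcal A$.*

*Proof.* The sum defines a locally constant function $r_i$ on $\pi^{-1}(B_0^*)$. Slightly smoothing the union of the lines other than $L_i$ gives a curve $L_i\cup C\in Z\cap B_0$. Near this curve, $r_i$ is the function (5), so it equals $\rho$. Since $B_0^*$ is connected, $r_i=\rho$ everywhere. Finally, $\varphi_{ji}=-\varphi_{ij}$ gives $d\rho=\sum_ir_i=0$. ∎

## 5. Proof of Theorem B

So far we have used the section only through homology. We now use the fundamental group of the fibre to contradict Corollary 4.2.

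### The local model

The family over $B_0^*$ is trivial away from the nodes and has the form $xy=t_e$ near each node. Topologically it is therefore the flat $\Sigma$-bundle in which $\tau_e$ acts by a Dehn twist $T_e$ supported in a thin annulus about $c_e$. These annuli are disjoint. The points of intersection with $\ell$ are constant sections $x_i\in\Sigma_i$, lying outside the annuli.

Explicitly, write $T^{\mathbf n}=\prod T_e^{n_e}$ for $\mathbf n\in\mathbb Z^E$, and let $(\tilde B,\tilde b)$ be the universal cover of $(B_0^*,b)$. The family is the quotient of $\tilde B\times\Sigma$ by $(z\cdot\mathbf n,x)\sim(z,T^{\mathbf n}x)$.

Let $\tilde\Sigma$ be the universal cover of $\Sigma$, with deck group $\Gamma$. Let $G$ be the group of all lifts to $\tilde\Sigma$ of the maps $T^{\mathbf n}$. Put $J=k\mathbb Z^E$.

Fix $y\in S$. The sheet of $s$ through $y$ gives a map $f:\tilde B\to\Sigma$ with $T^{\mathbf n}f(z\cdot\mathbf n)=f(z)$ for $\mathbf n\in J$. Choose a lift $\tilde f:\tilde B\to\tilde\Sigma$. For each $\mathbf n\in J$ there is a unique lift $\theta(\mathbf n)$ of $T^{\mathbf n}$ with
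$$\theta(\mathbf n)\tilde f(z\cdot\mathbf n)=\tilde f(z)\qquad\text{for all }z .$$
By uniqueness, $\theta:J\to G$ is a homomorphism.

### The dual tree

The lifts of the curves $c_e$ cut $\tilde\Sigma$ into regions. These regions are the vertices of a tree whose edges are the lifted curves. The group $G$ acts on the tree. There are no inversions, because adjacent regions lie over different pieces $\Sigma_i$.

Let $\Omega$ be a region over $\Sigma_i$. Its stabilizer $\Gamma_\Omega\cong\pi_1(\Sigma_i)$ in $\Gamma$ is free of rank $d-2\ge2$. Let $t_\Omega(\mathbf n)$ be the lift of $T^{\mathbf n}$ that is the identity on $\Omega$ outside the lifted annuli. We need three properties.

**(a)** The lifts $t_\Omega(\mathbf n)$ commute with $\Gamma_\Omega$ and fix all edges at $\Omega$. The stabilizer of $\Omega$ in $G$ is $\Gamma_\Omega\times t_\Omega(\mathbb Z^E)$. This follows from the definition and uniqueness of lifts.

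**(b)** A lift of $T^{\mathbf n}$ fixing two distinct edges at $\Omega$ equals $t_\Omega(\mathbf n)$. Indeed, give $\Sigma$ a hyperbolic metric in which the $c_e$ are geodesics. A nontrivial deck transformation preserves only one geodesic, so the claim follows from (a).

**(c)** If $\Omega,\Omega'$ are adjacent along a lift of $c_e$ and $t_\Omega(\mathbf n)=t_{\Omega'}(\mathbf n)$, then $n_e=0$. Indeed, the two lifts differ by the $n_e$-th power of a generator of the stabilizer in $\Gamma$ of that edge.

For any region $\Omega$ over $\Sigma_i$, we can write
$$\theta(\tau_e^k)=\gamma_e\,t_\Omega(\tau_e^k),\qquad\gamma_e\in\Gamma .$$

These elements determine the affine action on $A_y$, as follows. Choose a lift $\tilde x\in\Omega$ of $x_i$, and let $\eta$ be the projection of a path from $\tilde x$ to $\tilde f(\tilde b)$. Choose a rational 1-chain $w$ with
$$\partial w=x_i-\tfrac1d\textstyle\sum_jx_j .$$
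Then $v=w+\eta$ lies in $A_y$.

Transport along $\tau_e^k$ takes $w$ to $w+k\langle w,c_e\rangle a_e$. It takes $\eta$ to the projection of a path from $\theta(\tau_e^k)\tilde x=\gamma_e\tilde x$ to $\tilde f(\tilde b)$. Writing $[\gamma_e]\in H$ for the homology class of $\gamma_e$, we get
$$k\,\varphi_{\tau_e,a_e}(v)\,a_e=\tau_e^kv-v=k\langle w,c_e\rangle a_e-[\gamma_e]. \tag{7}$$
In particular, $[\gamma_e]\in\mathbb Qa_e$.

**Lemma 5.1.** *There are a region $\Omega$ and an edge $e_0\in E$ such that $[\gamma_e]=0$ for all $e\ne e_0$.*

*Proof.* A finitely generated abelian group acting on a tree without inversions either fixes a vertex, or preserves a line and acts on it by translations, not all trivial [Se, I.6.4–6.5]. Apply this to $\theta(J)$.

Suppose $\theta(J)$ fixes a vertex $\Omega$. By (a), the $\gamma_e$ are commuting elements of the free group $\Gamma_\Omega$, so they lie in a cyclic subgroup. Their classes span a subspace of $H$ of dimension at most one. Since $[\gamma_e]\in\mathbb Qa_e$, statement (3) shows that at most one of them is nonzero.

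Otherwise, $J$ translates a line through a nonzero homomorphism $\chi:J\to\mathbb Z$. Choose adjacent vertices $\Omega,\Omega'$ on this line, separated by a lift of some $c_{e_0}$. If $\mathbf n\in\ker\chi$, then $\theta(\mathbf n)$ fixes the line pointwise. By (b),
$$t_\Omega(\mathbf n)=\theta(\mathbf n)=t_{\Omega'}(\mathbf n),$$
and by (c), $n_{e_0}=0$.

Thus $\ker\chi\subset\{\mathbf n\in J:n_{e_0}=0\}$. Both groups are kernels of nonzero homomorphisms $J\to\mathbb Z$, so they are equal. Hence, for $e\ne e_0$, we have $\tau_e^k\in\ker\chi$ and $\gamma_e=1$. ∎

### The contradiction

Take $\Omega$ and $e_0$ from Lemma 5.1, with $\Omega$ lying over $\Sigma_i$. Since $d\ge4$, there is an index $h$ different from $i$ and from both endpoints of $e_0$. By (7), $\varphi_{hj}(v)=\langle w,c_{hj}\rangle$ for all $j\ne h$. The part of $\partial w$ in $\Sigma_h$ is $-\frac1dx_h$, so
$$\sum_{j\ne h}\varphi_{hj}(v)=\langle w,\partial\Sigma_h\rangle=\pm\frac1d\ne0 .$$
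This contradicts Corollary 4.2 and proves Theorem B. ∎

## 6. Proof of Corollary C

Suppose the Birman sequence splits over a finite-index subgroup $\Gamma_0\subset\mathrm{Mod}(\Sigma_3)$. Smooth plane quartics have genus 3. Let $Y\to U_{4,2}$ be the connected finite cover corresponding to the preimage of $\Gamma_0$ under the monodromy homomorphism.

The group $\mathrm{Diff}_0(\Sigma_3)$ is contractible [EE]. So the family over $Y$ is pulled back from the universal $\Sigma_3$-bundle over $B\mathrm{Mod}(\Sigma_3)$. That bundle has aspherical base and total space, and its sequence of fundamental groups is the Birman sequence.

The splitting lifts the classifying map of $Y$ on fundamental groups. By asphericity and the homotopy lifting property, the classifying map itself lifts. This gives a virtual section over $U_{4,2}$, contradicting Theorem B. ∎

## References

- [BC] I. Banerjee, W. Chen, *Choosing points on cubic plane curves: rigidity and flexibility*, arXiv:2101.03824.
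- [Ch] W. Chen, *Obstructions to choosing distinct points on cubic plane curves*, Adv. Math. 340 (2018); arXiv:1806.10207.
- [CS] L. Chen, N. Salter, *The Birman exact sequence does not virtually split*, Math. Res. Lett. 28 (2021); arXiv:1804.11235.
- [Di] A. Dimca, *Singularities and Topology of Hypersurfaces*, Springer, 1992.
- [EE] C. Earle, J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).
- [Fa] B. Farb, *Rigidity of moduli spaces and algebro-geometric constructions*, arXiv:2302.06369.
- [FH] E. Fadell, S. Husseini, *An ideal-valued cohomological index theory with applications to Borsuk–Ulam and Bourgin–Yang theorems*, Ergodic Theory Dynam. Systems 8 (1988).
- [GLS] G.-M. Greuel, C. Lossen, E. Shustin, *Introduction to Singularities and Deformations*, Springer, 2007.
- [Go] R. Godement, *Topologie algébrique et théorie des faisceaux*, Hermann, 1958.
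- [Ha] R. Hain, *Rational points of universal curves*, J. Amer. Math. Soc. 24 (2011); arXiv:1001.5008.
- [La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).
- [LLSS] W. Li, D. Litt, N. Salter, P. Srinivasan, *Surface bundles and the section conjecture*, Math. Ann. 386 (2023).
- [LW] M. Luo, T. Watanabe, *The section conjecture for generic pointed curves*, arXiv:2610.24986.
- [Se] J.-P. Serre, *Trees*, Springer, 1980.
- [Ya] J. Yao, *Rigidity of multisections to the universal cubic plane curve*, arXiv:2607.14128.
- [Zs] K. Zsigmondy, *Zur Theorie der Potenzreste*, Monatsh. Math. Phys. 3 (1892).
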